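\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hess}{\operatorname{Hess}}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[Lemma]{Remark}

\title{Finiteness of Totally Magnetic Hypersurfaces Without Analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

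\begin{document}

\begin{abstract}
We prove that a smooth magnetic system with Anosov $s$-magnetic flow, on a closed manifold of dimension at least three, has only finitely many complete totally $s$-magnetic hypersurfaces, all of them closed, unless the magnetic form vanishes and the metric is hyperbolic. This removes real-analyticity from theorems of Marshall Reber--Terek and Filip--Fisher--Lowe, and it is new already for negatively curved Riemannian metrics. The same conclusion holds for odd semi-spray Anosov flows whose weak stable and unstable bundles are transverse to the vertical.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$. A Riemannian metric $g=\langle\cdot,\cdot\rangle$ and a closed $2$-form $\sigma$ make up a \emph{magnetic system}, whose trajectories solve
\[
\frac{D\dot\gamma}{dt}=\mathrm Y(\dot\gamma),\qquad\text{where }\langle \mathrm Y v,w\rangle=\sigma(v,w).
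\]
Trajectories have constant speed, and those of speed $s>0$ define the \emph{$s$-magnetic flow}. A submanifold is \emph{totally $s$-magnetic} if the trajectories of speed $s$ that are tangent to it stay in it. For $\sigma=0$ this means totally geodesic. Throughout, all data are $C^\infty$. Hypersurfaces are connected and immersed, and we do not distinguish them from their covers. A metric is \emph{hyperbolic} if it has constant negative curvature.

In a closed hyperbolic manifold of dimension $n\ge3$, a complete totally geodesic hypersurface is closed or dense, by Ratner \cite{Ratner} and Shah \cite{Shah}. If there are infinitely many closed ones, then the manifold is arithmetic, by Bader, Fisher, Miller and Stover \cite{BFMS} and, for $n=3$, Margulis and Mohammadi \cite{MM}. In variable negative curvature, Zeghib \cite{Zeghib} proved finiteness for hypersurfaces without self-intersections. Filip, Fisher and Lowe \cite{FFL} proved that a \emph{real-analytic} metric with Anosov geodesic flow and infinitely many closed totally geodesic hypersurfaces is hyperbolic. In negative curvature they reached the same conclusion from one complete non-closed hypersurface, provided that $4\nmid n$ and $n\ne134$. Marshall Reber and Terek \cite{MRT} extended the first of these results to real-analytic magnetic systems whose $s$-magnetic sectional curvature is negative or, more generally, whose $s$-magnetic flow is Anosov.

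Both \cite{FFL} and \cite{MRT} rest on the dimension theory of analytic sets. The smooth case is raised in \cite[Section 1]{FFL}, and it is recorded as a conjecture in \cite[Section 1]{Miller}. We settle it, for closed and non-closed hypersurfaces and in every dimension $n\geq3$.

\begin{theoremA}\label{A}
Let $(g,\sigma)$ be a smooth magnetic system on a closed connected manifold $M$ of dimension at least $3$, and let $s>0$. Assume that the $s$-magnetic flow is Anosov, or that the geodesic flow of $g$ is Anosov. If $M$ contains infinitely many closed totally $s$-magnetic hypersurfaces, or one that is complete and not closed, then $\sigma=0$ and $g$ is hyperbolic. In the first case $M$ is also arithmetic.
\end{theoremA}

In particular, a closed smooth manifold of nonconstant negative curvature and dimension at least $3$ has only finitely many complete totally geodesic hypersurfaces, and all of them are closed.

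We work with a wider class of flows. Let $\pi\colon UM\to M$ be the unit tangent bundle and $\V=\ker d\pi$. A \emph{semi-spray flow} $\varphi^t$ on $UM$ is the flow of an equation $D\dot\gamma/dt=F(\dot\gamma)$ with $F(v)\perp v$. It is \emph{odd} if $F(-v)=-F(v)$. A hypersurface $N$ is \emph{totally $\varphi$-invariant} if the generator $X$ of $\varphi^t$ is tangent to $UN$. This says that the second fundamental form satisfies $\mathrm{II}(v,v)=F(v)^\perp$ on $UN$. For an odd flow the two sides have opposite parity. Hence, as observed in \cite[Section 3.1]{MRT},
\begin{equation}\label{odd}
N\text{ is totally $\varphi$-invariant}\iff N\text{ is totally geodesic and }F(UN)\subseteq TN.
\end{equation}

We record hypersurfaces by their normals. A \emph{leaf} is the subset of $UM$ swept out by a unit normal field of a complete totally geodesic hypersurface. A \emph{family} is a closed union of leaves $Z\subseteq UM$ with $Z=-Z$. Let $\Lambda_Z$ be the compact set of unit vectors orthogonal to some $\nu\in Z$ with the same footpoint. Our hypothesis is
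\begin{equation}\label{H}
\parbox{.82\textwidth}{the leaves of $Z$ are totally $\varphi$-invariant, $\Lambda_Z$ is a hyperbolic set for $\varphi^t$, and over $\Lambda_Z$ the bundles $\E^{cs}=\E^s\oplus\R X$ and $\E^{cu}=\E^u\oplus\R X$ meet $\V$ trivially.}
\end{equation}
The last requirement is the transversality condition of \cite{MRT}, in the form in which it is used there. It is automatic for Anosov magnetic flows.

\begin{theoremA}\label{B}
Let $(M,g)$ be closed and connected with $n\ge3$, let $\varphi^t$ be an odd semi-spray flow, and let $Z$ be a family satisfying \eqref{H}. Then either $Z$ is a finite union of compact leaves, or $Z=UM$, the metric $g$ is hyperbolic and $\varphi^t$ is its geodesic flow.
\end{theoremA}

Marshall Reber and Terek ask whether their theorem extends to odd semi-spray flows. Theorem~\ref{B} shows that it does under the transversality condition, with no need for an invariant volume or for an assumption on conjugate points. Moreover, hyperbolicity is required only along the hypersurfaces.

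The proof has two independent halves. Let $Z'\subseteq Z$ be the union of the leaves that are not transversally isolated. A \emph{minimal set} is a minimal nonempty closed union of leaves. We say that $g$ \emph{has curvature $-c$ at $x$} if every $2$-plane in $T_xM$ has sectional curvature $-c$.

\begin{theoremA}\label{C}
In the setting of Theorem~\ref{B}, let $Z_0\subseteq Z'$ be a minimal set. Then there is $c>0$ such that $g$ has curvature $-c$ at every point of $\pi(Z_0)$.
\end{theoremA}

\begin{theoremA}\label{D}
Let $(M,g)$ be any closed connected Riemannian manifold with $n\ge3$, let $Z$ be a family, and let $Z_0\subseteq Z'$ be a minimal set. If $g$ has curvature $-c<0$ at every point of $\pi(Z_0)$, then $g$ is hyperbolic and $Z=UM$.
\end{theoremA}

For Theorem~\ref{C} we replace the jump in analytic dimension of \cite{FFL} by a jump in the dimension of the smooth Zariski tangent space of $Z$. We then show that hyperbolicity forces this space to be everything. For Theorem~\ref{D} we adapt Margulis' argument with unipotent minimal sets \cite{Margulis}, as used for hyperplanes in \cite{Shah,MMO}. The difficulty is that the frame bundle is homogeneous only along $Z_0$, and only infinitesimally. We overcome it by using the frame flow to perform every unipotent displacement at a microscopic scale.

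The conjecture recorded in \cite{Miller} also concerns maximal totally geodesic submanifolds of higher codimension. We do not prove that part; see Remark~\ref{limits}.

\smallskip
\noindent\textbf{Organization of the paper.} Section~\ref{prelim} collects facts on families of hypersurfaces and on hyperbolic dynamics. Section~\ref{dyn} studies the linear holonomy of a family and proves Theorem~\ref{C}. Section~\ref{rig} proves Theorem~\ref{D} and then deduces Theorems~\ref{B} and~\ref{A}.

\section{Preliminaries}\label{prelim}

The letter $C$ denotes positive constants which may change from line to line. Our curvature convention is $R(u,w)=[\nabla_u,\nabla_w]-\nabla_{[u,w]}$.

\subsection{Families of hypersurfaces}

For $\nu\in UM$, let $\cD_\nu\subseteq T_\nu UM$ be the horizontal lift of $\nu^\perp$. The $(n-1)$-dimensional integral manifolds of $\cD$ are the parallel unit normal fields along hypersurfaces. So the leaves are the connected integral manifolds that are complete for the metric pulled back from $M$. We regard a leaf $L$ also as an immersed hypersurface of $M$, and write $\tilde L$ for its universal cover. The Codazzi equation gives
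\begin{equation}\label{codazzi}
R(u,w)\nu=0\qquad\text{for all }\nu\in L\text{ and }u,w\in\nu^\perp.
\end{equation}

\begin{Lemma}\label{closed}
If $\varphi^t$ is odd, then the union $Z^\varphi$ of all totally $\varphi$-invariant leaves is a family.
\end{Lemma}

\begin{proof}
For $w\in\nu^\perp$, let $e_\nu(w)$ be the parallel transport of $\nu$ along $\exp(tw)$, $0\le t\le1$. If $\nu\in Z^\varphi$, then $e_\nu$ maps into the leaf of $\nu$. By continuity, for $\nu$ in the closure of $Z^\varphi$ the map $e_\nu$ is tangent to $\cD$ and takes values in this closure. It also embeds a neighborhood of $0$. So the closure is a union of integral manifolds, and the maximal ones are geodesically complete. The remaining condition in \eqref{odd} is closed.
\end{proof}

Let $Z$ be a closed union of leaves. Take a small $n$-disc $\Sigma$ transverse to $\cD$ and a local frame $\xi_1,\dots,\xi_{n-1}$ of $\cD$. The time-one flows of the fields $\sum w_k\xi_k$ give a smooth chart $\Sigma\times\mathbb B^{n-1}$ of $UM$ in which $Z=(Z\cap\Sigma)\times\mathbb B^{n-1}$. The slices of this product are the \emph{plaques}. Thus $Z$ is a lamination, and its holonomy maps are restrictions of smooth local diffeomorphisms between transversals.

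The set $Z'$ consists of the points that are not isolated in $Z\cap\Sigma$. It is a closed union of leaves. If it is empty, then $Z$ is a compact manifold, hence a finite union of compact leaves. In particular, a minimal set $Z_0$ is either a compact leaf or satisfies $Z_0'=Z_0$.

\subsection{Zariski tangent spaces}

For $\nu\in Z$, put
\[
T_\nu Z=\bigcap\bigl\{\ker d_\nu h \mid h\in C^\infty(UM),\ h|_Z=0\bigr\},\qquad V_\nu=T_\nu Z/\cD_\nu\subseteq E_\nu=T_\nu UM/\cD_\nu .
\]
The following properties are immediate from the definition. The union of the spaces $T_\nu Z$ is closed in $TUM$. Local diffeomorphisms that preserve $Z$ preserve these spaces. Two smooth maps that agree on $Z$ near $\nu$ have the same derivative on $T_\nu Z$. Finally, in any chart,
\begin{equation}\label{secant}
\parbox{.8\textwidth}{if $\nu_i\ne\nu_i'$ are points of $Z$ which both tend to $\nu$, then every limit of $(\nu_i'-\nu_i)/|\nu_i'-\nu_i|$ lies in $T_\nu Z$.}
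\end{equation}
So $\dim V_\nu$ is upper semicontinuous, constant along leaves, and positive on $Z'$. It is therefore constant on a minimal set $Z_0\subseteq Z'$, and
\begin{equation}\label{bundle}
V\text{ is a nonzero continuous subbundle of $E$ over }Z_0.
\end{equation}

\subsection{Hyperbolic sets and horospherical flows}

We refer to \cite{FH} for hyperbolic sets and their invariant manifolds. Let $\Lambda$ be a compact hyperbolic set of $\varphi^t$, with rate $\lambda>0$. We use two standard facts, valid for small $\varepsilon>0$ and points of $\Lambda$. First,
\begin{equation}\label{hyp1}
\parbox{.8\textwidth}{if $v'\in W^s_{\rm loc}(v)$ and their orbits stay $\varepsilon$-close for times in $[-T,0]$, then $d(v,v')\le Ce^{-\lambda T}$.}
\end{equation}
Second,
\begin{equation}\label{hyp2}
\parbox{.8\textwidth}{if $d(v_i,v_i')\to0$, their orbits stay $\varepsilon$-close for times in $[0,t_i]$, and $(\varphi^{t_i}v_i,\varphi^{t_i}v_i')\to(v,v')$, then $v'\in W^u_{\rm loc}(v)$.}
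\end{equation}
To see \eqref{hyp2}, replace $v_i'$ by the point of $W^u_{\rm loc}(v_i)\cap W^{cs}_{\rm loc}(v_i')$. Its forward orbit stays within $Cd(v_i,v_i')$ of that of $v_i'$.

We also use the following consequence of Veech's unique ergodicity theorem \cite{Veech}:
\begin{equation}\label{veech}
\parbox{.8\textwidth}{for $m\ge2$, a maximal unipotent subgroup of $\mathrm{SO}_0(m,1)$ acts minimally on the quotient of $\mathrm{SO}_0(m,1)$ by any cocompact lattice.}
\end{equation}

\section{Dynamical geometry of a family}\label{dyn}

In this section $\varphi^t$ is odd, $Z$ satisfies \eqref{H}, and $Z_0\subseteq Z'$ is a minimal set. We aim to show that $V=E$ over $Z_0$.

\subsection{Linear holonomy}

Let $K$ be the Levi-Civita connector. We identify $E_\nu$ with $\R\oplus\nu^\perp$ through $\zeta\mapsto(\langle d\pi\zeta,\nu\rangle,-K\zeta)$, and we put $Su=-R(u,\nu)\nu$ for $u\in\nu^\perp$.

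\begin{Lemma}\label{hess}
Let $\nu$ be a point of a leaf $L$ of $Z$. Each element of $V_\nu$ is the $1$-jet $(f,\nabla f)$ of a unique function $f$ on $\tilde L$ satisfying
\begin{equation}\label{eq:hess}
\Hess f=fS .
\end{equation}
The $1$-jets of $f$ at other points are the images of this element under the derivative of holonomy. In particular they lie in $V$.
\end{Lemma}

\begin{proof}
Holonomy maps along homotopic paths agree on $Z$, so their derivatives agree on $V$. The given element thus extends to a section $(f,\alpha)$ of $V$ over $\tilde L$. To differentiate it along a path in $L$, we realize the holonomy by the flow of a time-dependent section of $\cD$. This gives a variation $(x(t,\epsilon),\nu(t,\epsilon))$ of the path with $\langle\dot x,\nu\rangle=0$ and $D_t\nu=0$. Along the path, $f=\langle\partial_\epsilon x,\nu\rangle$ and $\alpha=-D_\epsilon\nu$. Using \eqref{codazzi}, we obtain
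\[
\dot f=\langle D_\epsilon\dot x,\nu\rangle=\langle\alpha,\dot x\rangle,\qquad D_t\alpha=-R(\dot x,\partial_\epsilon x)\nu=fS\dot x.\qedhere
\]
\end{proof}

Equation \eqref{eq:hess} is studied in its own right in \cite{HPW}. We write $f\in V$ for the functions just obtained, and set $\|f\|=(f^2+|\nabla f|^2)^{1/2}$. If $f\ne0$, then $\|f\|$ never vanishes, and along unit speed curves
\begin{equation}\label{ode}
\Bigl|\frac d{dt}\log\|f\|\Bigr|\le C,\qquad \Bigl|\frac D{dt}\nabla f\Bigr|\le C|f|.
\end{equation}

Let $\cF$ be the manifold of orthonormal pairs $(\nu,v)$ tangent to $M$, and let $I\subseteq\cF$ be the set of those with $\nu\in Z$. It is laminated by the unit tangent bundles $UL$ of the leaves. We lift $\varphi^t$ to a smooth flow $\hat\varphi^t$ on $\cF$ by Fermi--Walker transport,
\[
D\nu/dt=-\langle F(v),\nu\rangle v .
\]
By \eqref{odd}, $\nu$ is parallel along orbits in $I$, so $\hat\varphi^t$ preserves each $UL$.

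For $(\nu,v)\in I$, let $\T=T_vUL\subseteq T_vUM$. The map $\zeta\mapsto(\langle d\pi\zeta,\nu\rangle,\langle K\zeta,\nu\rangle)$ identifies $\cN=T_vUM/\T$ with $\R^2$. Both $\T$ and $\cN$ are continuous bundles over $I$ on which $d\varphi^t$ acts.

\begin{Lemma}\label{normal}
The following hold over $I$.
\begin{enumerate}[\normalfont(i)]
\item $\T=(\T\cap\E^s)\oplus\R X\oplus(\T\cap\E^u)$, and $d\pi$ maps both $\T\cap\E^{cs}$ and $\T\cap\E^{cu}$ isomorphically onto $TL$.
\item The images of $\E^s$ and $\E^u$ in $\cN$ are complementary lines $\ell^s$ and $\ell^u$. Neither equals $\{0\}\times\R$.
\item If $f\in V$ and $\gamma$ is a trajectory in $\tilde L$, then $j_f(t)=(f(\gamma(t)),df(\dot\gamma(t)))$ is an orbit of $d\varphi^t$ in $\cN$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The dimensions of $\E^{cs}$ and $\E^{cu}$ add up to $2n$. So \eqref{H} implies that $d\pi$ maps each of them isomorphically onto $TM$. Their intersections with $\T$ inject into $TL$, and so have dimension at most $n-1$.

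Suppose that $\dim(\T\cap\E^{cs})\le n-2$ at some point. As $\dim\T=2n-3$, there is an $(n-1)$-dimensional subspace of $\T$ meeting $\E^{cs}$ trivially. Its forward images approach $\E^u$. At an $\omega$-limit point we get $\dim(\T\cap\E^{cu})\ge n$, which is impossible. The same argument applies to $\E^{cu}$, and (i) follows because $X\in\T$.

By (i), $\ell^s$ and $\ell^u$ are complementary lines. If $\zeta\in\E^{cs}$ has $d\pi\zeta\in TL$, then $\zeta\in\T$ by (i), and likewise for $\E^{cu}$. This proves (ii).

On $I$ the flow $\hat\varphi^t$ induces the holonomy of $Z$. So its derivative induces on $V$ the linear holonomy of Lemma~\ref{hess}. For a curve $(\nu(\epsilon),v(\epsilon))$ in $\cF$ we have $\langle D_\epsilon v,\nu\rangle=-\langle v,D_\epsilon\nu\rangle$. Hence the equivariant projection $(\nu,v)\mapsto v$ induces the map $(f,\alpha)\mapsto(f,\langle\alpha,v\rangle)$ from $E_\nu$ to $\cN$. This gives (iii).
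\end{proof}

By (i) and compactness of $I$, the flows on the manifolds $U\tilde L$ are Anosov with uniform bounds. The stable manifold theorem gives them complete weak and strong invariant manifolds, and the strong ones have dimension $n-2\ge1$. A weak stable or weak unstable manifold projects to $\tilde L$ by a uniformly locally bi-Lipschitz map, which is therefore a covering. Thus
\begin{equation}\label{graph}
\parbox{.8\textwidth}{each weak stable or weak unstable manifold in $U\tilde L$ is the graph of a unit vector field on all of $\tilde L$, with uniformly bounded derivative.}
\end{equation}

Let $\gamma$ be the trajectory of $v\in U\tilde L$. We call $f\in V$ \emph{stable at $v$} if $j_f(0)\in\ell^s$. In that case Lemma~\ref{normal}(ii) and \eqref{ode} give, for $t\ge t'$,
\begin{equation}\label{stable}
|f(\gamma(t))|\le Ce^{-\lambda(t-t')}|f(\gamma(t'))|,\qquad \|f\|(\gamma(t))\le C\|f\|(\gamma(t')).
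\end{equation}
If $f$ is not stable at $v$, then $\|f\|$ is unbounded on $\gamma([0,\infty))$. By \eqref{ode}, stability at $v$ therefore implies stability at every point of the weak stable manifold of $v$.

\subsection{Fullness of the tangent space}

Let $B$ be the set of $(\nu,v)\in I$ with $\nu\in Z_0$ such that every $f\in V_\nu$ is stable at $v$, and some $f\in V_\nu$ is positive on $\tilde L$.

A nonzero solution of \eqref{eq:hess} changes sign at each of its zeros. So a nonzero limit of positive solutions is positive, and the unit $1$-jets of positive solutions over $Z_0$ form a compact set. It follows that $|d\log f|\le C$ for all positive $f\in V$ over $Z_0$. Together with \eqref{bundle}, it also follows that $B$ is compact. Moreover, $B$ is a union of leafwise weak stable manifolds.

\emph{Reversing time} means replacing $\varphi^t$ by $v\mapsto-\varphi^{-t}(-v)$. This is again an odd semi-spray flow satisfying \eqref{H}, with stable and unstable directions exchanged.

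\begin{Lemma}\label{nonempty}
If $V\ne E$ over $Z_0$, then $B\ne\varnothing$, possibly after reversing time.
\end{Lemma}

\begin{proof}
By \eqref{bundle}, there is $\nu\in Z_0$ at which some element of $V_\nu$ does not vanish as a function. Let $(a,w)\in\R\oplus\nu^\perp$ be a nonzero vector orthogonal to $V_\nu$. Then $w\ne0$. For $v=w/|w|$, the vectors $j_f(0)$ with $f\in V_\nu$ fill a line $\ell\subseteq\cN$. Reversing time if necessary, we may assume that $\ell\ne\ell^u$.

Choose $t_i\to\infty$ with $\hat\varphi^{-t_i}(\nu,v)\to(\nu_\infty,v_\infty)$. The backward images of $\ell$ approach $\ell^s$. So, by \eqref{bundle}, every element of $V_{\nu_\infty}$ is stable at $v_\infty$.

Fix $f\in V_\nu$ with $j_f(0)\ne0$. Since $j_f(0)\notin\ell^u$, we have
\[
|j_f(t)|\le Ce^{-\lambda(t-t')}|j_f(t')|\qquad\text{for }t'\le t\le0,
\]
with a constant depending on $f$. Integrating the second inequality of \eqref{ode} over $[t,0]$ shows that $\|f\|(\gamma(t))\le C|j_f(t)|$ for $t\le0$. Hence the normalized $1$-jets of $f$ at $\gamma(-t_i)$ subconverge to a nonzero $f_\infty\in V_{\nu_\infty}$ such that $\|f_\infty\|\to0$ along the forward trajectory of $v_\infty$. By \eqref{ode}, the same holds along every trajectory of its weak stable manifold.

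By \eqref{graph}, one of these trajectories starts at any given point of the leaf. If $f_\infty$ vanished at that point, it would vanish on the forward trajectory by \eqref{stable}. Then $|\nabla f_\infty|$ would be a nonzero constant there by \eqref{ode}, a contradiction. So one of $\pm f_\infty$ is positive.
\end{proof}

\begin{Lemma}\label{branch}
Suppose that $v,v'\in U\tilde L$ lie on the same strong unstable manifold and both project to $B$. Then $v=v'$.
\end{Lemma}

\begin{proof}
Let $\gamma_0$ and $\gamma_1$ be the trajectories of $v$ and $v'$. We first show that $\gamma_1(T)$ stays at bounded distance from $\gamma_0$ as $T\to\infty$.

Let $\xi$ be the vector field on $\tilde L$ whose graph is the weak stable manifold of $v$, and let $\psi^t$ be its flow. Take a positive $f\in V$ and put $b_0=-\log f$. Then $|db_0|\le C$. By \eqref{stable}, $b_0$ increases by at least $\lambda t-C$ in time $t$, both along the orbits of $\psi^t$ and along $\gamma_1$. For a large fixed $t_0$, the average $b=t_0^{-1}\int_0^{t_0}b_0\circ\psi^t\,dt$ satisfies
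\[
|b-b_0|\le C,\qquad |db|\le C,\qquad db(\xi)\ge\lambda/2 .
\]
Given $T>0$, let $h$ be the maximum of $b$ on $\gamma_1([0,T])$. For $t\in[0,T]$ there is a unique $\tau(t)\ge0$ such that $c(t)=\psi^{\tau(t)}(\gamma_1(t))$ lies in $b^{-1}(h)$, and $\tau$ is $C^1$. The growth of $b$ along $\gamma_1$ gives
\[
\tau(T)\le C,\qquad \tau(t)\ge C^{-1}(T-t)-C .
\]
Modulo $\xi$, the derivative of $\psi^\tau$ has norm at most $Ce^{-\lambda\tau}$. Since $\dot c$ lies in $\ker db$, which is uniformly transverse to $\xi$, we get $|\dot c(t)|\le Ce^{-\lambda\tau(t)}$. So the length of $c$ is bounded independently of $T$. Now $c(T)$ is at bounded distance from $\gamma_1(T)$. The point $c(0)$ lies on the forward $\psi$-orbit of $\gamma_1(0)$, which stays at bounded distance from $\gamma_0$. This proves the claim.

The weak unstable manifold $W$ of $v$ contains both orbits, and it is bi-Lipschitz to $\tilde L$ by \eqref{graph}. So $\varphi^Tv'$ is joined to the orbit of $v$ by a path in $W$ of bounded length. As $W$ is simply connected, it carries a function with derivative $1$ along the flow whose level sets are the strong unstable manifolds. Push the path along the flow into the level set of $\varphi^Tv'$. We obtain a path of bounded length from $\varphi^Tv'$ to $\varphi^Tv$ in a strong unstable manifold. Flowing back gives $d(v,v')\le Ce^{-\lambda T}$ for all $T>0$.
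\end{proof}

\begin{Proposition}\label{full}
For every $\nu\in Z_0$ we have $T_\nu Z=T_\nu UM$.
\end{Proposition}

\begin{proof}
Otherwise we may assume that $B\ne\varnothing$, by Lemma~\ref{nonempty}. We will contradict Lemma~\ref{branch}. Give $\cF$ a metric for which $(\nu,v)\mapsto v$ is $1$-Lipschitz, put $m=\dim\cF$, and fix a small $\varepsilon>0$.

The set $B$ contains a short arc in a leafwise strong stable manifold. For large $T$, choose at least $e^{\lambda T/2}$ points on this arc with mutual distances at least $C^{-1}e^{-\lambda T/2}$. By the pigeonhole principle, two of their images under $\hat\varphi^{-T}$ satisfy
\[
d(p_T,p_T')\le Ce^{-\lambda T/2m}.
\]
By \eqref{hyp1}, the orbits of $p_T$ and $p_T'$ cannot stay $\varepsilon$-close throughout $[0,T]$. Let $t_T\le T$ be the first time at which their distance is $\varepsilon$. Then $t_T\to\infty$. Along a subsequence, $(\hat\varphi^{t_T}p_T,\hat\varphi^{t_T}p_T')$ converges to a pair $(q,q')$ in $B$ with $d(q,q')=\varepsilon$, whose backward orbits stay $\varepsilon$-close.

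We claim that $q$ and $q'$ lie over the same plaque. For each $\nu$, let $\Sigma_\nu$ be the small disc obtained by exponentiating $\cD_\nu^\perp$ in the Sasaki metric. For $\varepsilon$-close points $p=(\nu,v)$ and $p'=(\nu',v')$ of $I$, let $\delta(p,p')$ be the distance from $\nu$ to the point where the plaque of $\nu'$ meets $\Sigma_\nu$.

By \eqref{stable}, the linear holonomy along forward orbits in $B$ has norm at most some $C_1\ge1$ on $V$. By \eqref{secant} and compactness, for each $\tau>0$ there is therefore $\delta_\tau>0$ with the following property. If $p\in B$, $\delta(p,p')\le\delta_\tau$, $0\le t\le\tau$, and the two orbits stay $\varepsilon$-close up to time $t$, then
\[
\delta(\hat\varphi^tp,\hat\varphi^tp')\le2C_1\,\delta(p,p').
\]
Choose $\tau$ with $2C_1\le e^{\lambda\tau/4m}$. For large $T$ we may iterate this inequality up to time $t_T$, and we find $\delta(\hat\varphi^{t_T}p_T,\hat\varphi^{t_T}p_T')\le Ce^{-\lambda T/4m}$. This proves the claim.

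The backward orbits of $q$ and $q'$ stay $\varepsilon$-close, so they remain over a common plaque. By \eqref{hyp2}, their projections to $UM$ are backward asymptotic. Hence $q$ and $q'$ lift to distinct points of one strong unstable manifold in $U\tilde L$, contrary to Lemma~\ref{branch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The left side of \eqref{codazzi} defines a smooth section of a vector bundle over $UM$, and this section vanishes on $Z$. By Proposition~\ref{full}, its derivative vanishes at each $\nu\in Z_0$. Rotating $\nu$ towards $w\in\nu^\perp$, we get for $u_1,u_2\in\nu^\perp$
\[
R(u_1,u_2)w=\langle u_1,w\rangle Su_2-\langle u_2,w\rangle Su_1 .
\]
Take $u_1,u_2$ orthonormal and $w=u_1$. Pairing with $u_1$ gives $\langle Su_2,u_1\rangle=0$. So $S$ is a scalar $c=c(\nu)$. The displayed identity and \eqref{codazzi} now say that $g$ has curvature $-c$ at $\pi(\nu)$.

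Differentiating instead in the horizontal direction $\nu$ gives $(\nabla_\nu R)(u_1,u_2)\nu=0$. The second Bianchi identity then reads $dc(u_1)u_2=dc(u_2)u_1$. So $c$ is constant on leaves, and hence on $Z_0$ by continuity and minimality.

Similarly, $\langle F(v),\nu\rangle$ vanishes on $I$. Fix $(\nu,v)\in I$ with $\nu\in Z_0$, and rotate $\nu$ towards a vector $w\perp v,\nu$. Proposition~\ref{full} gives $\langle F(v),w\rangle=0$, so $F(v)=0$. Thus the trajectories in the leaves of $Z_0$ are geodesics. By Lemma~\ref{normal}(iii), the action on $\cN$ along them is that of the equation $\ddot f=cf$. This action is hyperbolic by Lemma~\ref{normal}(ii), so $c>0$.
\end{proof}

\section{Rigidity results}\label{rig}

Until the end of Section~\ref{prop} we work under the hypotheses of Theorem~\ref{D}, scaled so that $c=1$. Let $\Omega\subseteq M$ be the closed set of points at which $g$ has curvature $-1$.

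\subsection{Horospheres in the frame bundle}

Let $PM$ be the bundle of orthonormal frames $(e_1,\dots,e_n)$. Let $\cY_0\subseteq\cY\subseteq PM$ be the compact sets defined by $e_n\in Z_0$ and by $e_n\in Z$. Each $\xi\in\fg=\mathfrak{so}(n,1)=\mathfrak{so}(n)\oplus\R^n$ defines a vector field $\hat\xi$ on $PM$, the sum of a fundamental vertical field and a standard horizontal field. These fields trivialize $TPM$. We write $y*\xi$ for the time-one flow of $\hat\xi$ starting at $y$. By the structure equations, $[\hat\xi,\hat\eta]=\widehat{[\xi,\eta]}$ at every frame over $\Omega$.

Write $\fg=\fh\oplus\fr$. Here $\fh=\mathfrak{so}(n-1,1)$ corresponds to the hyperplane $e_n^\perp$, and $\fr\cong\R^{n-1,1}$ is its invariant complement. The flows of $\fh$ preserve $\cY$. On $\cY_0$, which is a union of frame bundles of complete hyperbolic manifolds, they extend to a right action of $H=\operatorname{Isom}(\HH^{n-1})$. For $y\in\cY_0$ and $\eta\in\fh$, the bracket relation shows that the time-one map of $\hat\eta$ has derivative $\Ad(\exp(-\eta))$ at $y$. Taylor's formula gives the following estimates for small $\xi,\xi'$, uniformly for bounded $\eta$:
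\begin{align}
(y*\xi)*\xi'&=y*\bigl(\xi+\xi'+O(|\xi|^2+|\xi'|^2)\bigr)&&(y\in PM),\label{E1}\\
(y*\xi)*\eta&=(y*\eta)*\bigl(\Ad(\exp(-\eta))\xi+O(|\xi|^2)\bigr)&&(y\in\cY_0,\ \eta\in\fh).\label{E2}
\end{align}

Let $A=\{a_t\}\subseteq H$ correspond to the frame flow along $e_1$. It acts on all of $PM$ and commutes with the rotations that fix $e_1$. Decompose $\fg=\fg^-\oplus\fg^0\oplus\fg^+$, where $\Ad(a_{-t})$ acts on the three summands by $e^{-t}$, $1$ and $e^t$. Decompose $\fh$ and $\fr$ in the same way, and write $\xi^+$ for the $\fg^+$-component of $\xi$. We give $PM$ the metric defined by an inner product on $\fg$ for which the three summands are orthogonal.

Put $U=\exp\fh^+$ and $U^-=\exp\fh^-$, and let $Q=\mathrm O(n-2)$ be the stabilizer of $e_1$ and $e_n$. The line $\fr^+$ is centralized by $QU$. We identify it with $\R$ so that $1$ has horizontal part $e_n$. Two matrix computations will be needed:
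\begin{gather}
\parbox{.8\textwidth}{if $0\ne\theta\in\fr$, then the polynomial $u\mapsto(\Ad(u^{-1})\theta)^+\in\fr^+$ on $U$ is not identically zero;}\label{F1}\\
\parbox{.8\textwidth}{if $1\ne\bar n\in U^-$, then the $A$-component of $u^{-1}\bar n$ in the open cell $U^-AQU$ is a nonconstant analytic function of $u\in U$ near $1$.}\label{F2}
\end{gather}
In suitable coordinates the polynomial in \eqref{F1} is $\theta^++\langle u,\theta^0\rangle+\frac12|u|^2\theta^-$. Statement \eqref{F2} is checked in a copy of $\mathfrak{sl}_2(\R)$.

The next lemma provides a substitute for the action of $\exp\fg^+$. It is a form of non-stationary linearization of unstable manifolds; compare \cite{Sadovskaya}.

\begin{Lemma}\label{Phi}
For $y\in\cY_0$ and $w\in\fg^+$, the limit
\[
\Phi_y(w)=\lim_{t\to\infty}\bigl((ya_{-t})*(e^{-t}w)\bigr)a_t
\]
exists and is continuous in $(y,w)$. It has the following properties.
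\begin{enumerate}[\normalfont(i)]
\item $d(\Phi_y(w),y*w)\le C|w|^2$ for $|w|\le1$, and $\Phi_y(w)=y\exp w$ for $w\in\fh^+$.
\item $\Phi_y(w)k=\Phi_{yk}(\Ad(k^{-1})w)$ for $k\in QA$.
\item If $y_i\in\cY_0$, $t_i\to\infty$, $y_ia_{t_i}\to z$ and $e^{t_i}\xi_i\to\xi\in\fg$, then $(y_i*\xi_i)a_{t_i}\to\Phi_z(\xi^+)$.
\item If $y'=\Phi_y(w)\in\cY_0$, then $\Phi_{y'}(w')=\Phi_y(w+w')$ for all $w'\in\fg^+$.
\item If $\Phi_y(w)\in\cY$, then $\Phi_y(w+\fh^+)\subseteq\cY$. The same holds with $\cY_0$ in place of $\cY$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The derivative of $a_1$ has norm $e$ on $\cY_0$. So at any $p\in PM$ its norm is at most $e\,(1+Cd(p,\cY_0))$. Let $r$ be small and $y\in\cY_0$. We claim that for integers $0\le k\le t$, the derivative of $a_k$ has norm at most $2e^k$ on the ball $B(y,re^{-t})$. Indeed, by induction the $l$-th image of the ball lies within $2re^{l-t}$ of $\cY_0$ for $l<k$, and $\prod_{l<k}(1+2Cre^{l-t})\le2$. For a larger radius, we bound the last few units of time by a global Lipschitz constant. Thus, for each $r>0$,
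\begin{equation}\label{lip}
d(pa_t,p'a_t)\le C_re^t\,d(p,p')\qquad\text{for }y\in\cY_0,\ t\ge0,\ p,p'\in B(y,re^{-t}).
\end{equation}

Let $\Phi^t_y(w)$ be the expression under the limit. By \eqref{E2} and \eqref{lip}, we have
\[
d(\Phi_y^{t+\tau}(w),\Phi_y^t(w))\le Ce^{-t}|w|^2
\]
for $0\le\tau\le1$ and bounded $w$. This gives locally uniform convergence and the estimate in (i). The rest of (i), and (ii), follow from the definition.

For (iii), fix $\tau>0$. By \eqref{E2}, $(y_i*\xi_i)a_\tau=(y_ia_\tau)*\xi_i'$, where
\[
e^{t_i-\tau}\xi_i'\to\xi^++e^{-\tau}\xi^0+e^{-2\tau}\xi^- .
\]
Apply \eqref{lip} for time $t_i-\tau$ to this point and to $(y_ia_\tau)*(e^{\tau-t_i}\xi^+)$. The upper limit of the distance from $(y_i*\xi_i)a_{t_i}$ to $\Phi_z(\xi^+)$ is then at most $Ce^{-\tau}$, with $C$ independent of $\tau$. Let $\tau\to\infty$.

Finally, let $y'=\Phi_y(w)$. By (i) and (ii), $y'a_{-t}=(ya_{-t})*(e^{-t}w+O(e^{-2t}))$. So \eqref{E1} and (iii) give
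\[
\bigl((y'a_{-t})*(e^{-t}w')\bigr)a_t\to\Phi_y(w+w').
\]
This proves (iv). It also proves (v), since the flows of $\fh$ preserve $\cY$ and $\cY_0$.
\end{proof}

Exchanging $a_t$ and $a_{-t}$, we obtain maps $\Phi^-_y\colon\fg^-\to PM$ with the corresponding properties.

\subsection{Unipotent drift}

\begin{Lemma}\label{drift}
Let $\cY_1\subseteq\cY_0$ be a minimal closed $QU$-invariant set. There are arbitrarily small pairs $(\beta,\tau)\ne(0,0)$ in $\fr^+\times\R$ such that $\Phi_z(\beta)a_\tau\in\cY_1$ for some $z\in\cY_1$.
\end{Lemma}

\begin{proof}
We first note that $QU$ acts freely on $\cY_0$. Suppose that $ku$ fixes $y$, with $k\in Q$ and $u\in U$. Then $k\,a_tua_{-t}$ fixes $ya_{-t}$, and it tends to $k$ as $t\to\infty$. So $k$ fixes a frame, and $k=1$. As the action of $H$ on the compact set $\cY_0$ is locally free, $u=1$ as well.

Fix $y\in\cY_1$. The limit points of $yh$, as $h\to\infty$ in $QU$, form a nonempty closed invariant set. By minimality there are thus $h_i\to\infty$ in $QU$ with $y_i=yh_i\to y$.

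\smallskip\noindent\emph{Step 1: the relative position of $y$ and $y_i$.}
Write $y_i=y*\xi_i$, and use the coordinates $\xi\mapsto y*\xi$. Consider triples $(w^-,\zeta,w^+)\in\fg^-\oplus\fg^0\oplus\fg^+$ of norm at most $2|\xi_i|$. By \eqref{E1} and Lemma~\ref{Phi}(i), the difference of the coordinates of $\Phi_y(w^+)\exp\zeta$ and $\Phi^-_{y_i}(w^-)$ is
\[
w^++\zeta-w^--\xi_i+O(|\xi_i|^2).
\]
It depends continuously on the triple. For large $i$, Brouwer's theorem gives a triple for which the two points coincide.

Write $\exp\zeta=\exp(\kappa_i)k_ia_{\tau_i}$ with $\kappa_i\in\fr^0$ and $k_i\in Q$ near $1$. Multiply the two points by $(k_ia_{\tau_i})^{-1}$. Then absorb the $\fh^\pm$-components of the arguments into the base points, using Lemma~\ref{Phi}(i), (ii) and (iv). We obtain $p_i=y\exp u_i\in\cY_1$ and $p_i'\in\cY_0$ with
\begin{equation}\label{rel}
\Phi^-_{p_i'}(\beta_i^-)=\Phi_{p_i}(\beta_i^+)\exp\kappa_i,\qquad p_i'\exp(\bar u_i)a_{\tau_i}=y_ik_i^{-1}\in\cY_1 .
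\end{equation}
Here $u_i\in\fh^+$, $\bar u_i\in\fh^-$, $\beta_i^\pm\in\fr^\pm$, $\kappa_i$ and $\tau_i$ all tend to $0$.

Suppose that $\beta_i^-$, $\kappa_i$ and $\bar u_i$ all vanish for infinitely many $i$. For these $i$ we have $\Phi_{p_i}(\beta_i^+)a_{\tau_i}\in\cY_1$. If also $(\beta_i^+,\tau_i)=(0,0)$, then $h_i=\exp(u_i)k_i$ by freeness, which is false for large $i$. So the lemma holds in this case.

\smallskip\noindent\emph{Step 2: renormalization.}
Otherwise, define $t_i\to\infty$ by
\[
\max\bigl(e^{t_i}|\kappa_i|,\ e^{2t_i}|\beta_i^-|,\ e^{t_i}|\bar u_i|\bigr)=1,
\]
and put $q_i=p_ia_{-t_i}$ and $q_i'=p_i'a_{-t_i}$. The first identity in \eqref{rel} becomes
\[
\Phi^-_{q_i'}(e^{t_i}\beta_i^-)=\Phi_{q_i}(e^{-t_i}\beta_i^+)\exp\kappa_i .
\]
Hence $q_i'=q_i*\theta_i$, where $\theta_i=e^{-t_i}\beta_i^++\kappa_i-e^{t_i}\beta_i^-+O(e^{-2t_i})$. After passing to a subsequence,
\[
e^{t_i}\theta_i\to\theta\in\fr^0\oplus\fr^-,\qquad e^{t_i}\bar u_i\to\bar u\in\fh^-,\qquad(\theta,\bar u)\ne(0,0).
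\]
The set $\cY_1a_{-t_i}$ is $QU$-invariant. It contains $q_i$ and, by \eqref{rel}, also $q_i'\exp(e^{t_i}\bar u_i)a_{\tau_i}$.

Fix $u\in U$ near $1$, and write
\[
u^{-1}\exp(e^{t_i}\bar u_i)a_{\tau_i}\in\bar n_i\,a_{\tau_i'}\,QU,\qquad\bar n_i\in U^- .
\]
The elements $\bar n_i$ are bounded, and $\tau_i'\to\tau(u)$, where $a_{\tau(u)}$ is the $A$-component of $u^{-1}\exp\bar u$. Both $q_iu$ and $q_i'u\bar n_ia_{\tau_i'}$ lie in $\cY_1a_{-t_i}$. Along a further subsequence, $q_iua_{t_i}\to z\in\cY_1$. By \eqref{E2} and Lemma~\ref{Phi}(iii),
\[
q_i'ua_{t_i}\to\Phi_z(\beta(u)),\qquad\text{where }\beta(u)=(\Ad(u^{-1})\theta)^+ .
\]
Since $a_{-t_i}\bar n_ia_{t_i}\to1$, we conclude that $\Phi_z(\beta(u))a_{\tau(u)}\in\cY_1$.

The analytic map $u\mapsto(\beta(u),\tau(u))$ vanishes at $u=1$. By \eqref{F1} and \eqref{F2} it does not vanish identically. So it takes arbitrarily small nonzero values.
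\end{proof}

We now distinguish two cases. If $Z_0$ is a compact leaf, put $(Z_*,\cY_*)=(Z,\cY)$. If it is not, put $(Z_*,\cY_*)=(Z_0,\cY_0)$. In both cases $Z_0\subseteq Z_*'$. For $y\in\cY_0$, let
\[
J_y=\{\beta\in\fr^+\mid\Phi_y(\beta)\in\cY_*\}.
\]
This is a closed subset of $\R$ containing $0$. By Lemma~\ref{Phi}, we have $J_{ya_t}=e^tJ_y$, and $J_{yh}=J_y$ for $h\in QU$. For each $\beta$, the set $\{y\mid\beta\in J_y\}$ is closed and $QU$-invariant. So $J_y$ is constant on every minimal closed $QU$-invariant set.

\begin{Lemma}\label{nontrivial}
Every nonempty closed $AU$-invariant set $\cY_1\subseteq\cY_0$ contains a point $z$ with $J_z\ne\{0\}$.
\end{Lemma}

\begin{proof}
Take $y\in\cY_1$. Since $Z_0\subseteq Z_*'$, there are frames in $\cY_*$ tending to $y$ that do not lie over its plaque. Write them as $(y*\theta_i)*\eta_i$, with small $\theta_i\in\fr$ and $\eta_i\in\fh$. Then $y*\theta_i\in\cY_*$ and $0\ne\theta_i\to0$. We may assume that $\theta_i/|\theta_i|\to\theta$.

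By \eqref{F1}, there is $u=\exp\eta\in U$ with $\beta=(\Ad(u^{-1})\theta)^+\ne0$. Put $t_i=-\log|\theta_i|$, and let $z\in\cY_1$ be a limit point of $yua_{t_i}$. By \eqref{E2} and Lemma~\ref{Phi}(iii), the points $((y*\theta_i)*\eta)a_{t_i}$ of $\cY_*$ subconverge to $\Phi_z(\beta)$.
\end{proof}

\begin{Proposition}\label{ray}
For some $y\in\cY_0$, the set $J_y$ contains a half-line. If $Z_0$ is a compact leaf, then $J_y$ is independent of $y$ and contains $[0,\infty)$ or $(-\infty,0]$.
\end{Proposition}

\begin{proof}
If $Z_0$ is a compact leaf, then $QU$ acts minimally on $\cY_0$. Indeed, \eqref{veech} applies to each component of $\cY_0$, and $Q$ permutes the components transitively. So $J_y$ is independent of $y$, and hence invariant under dilations. It is not $\{0\}$, by Lemma~\ref{nontrivial}.

Otherwise $\cY_*=\cY_0$. Let $\cY_1\subseteq\cY_0$ be a minimal closed $QU$-invariant set, and let $J$ be the value of $J_y$ on it. For each pair $(\beta,\tau)$ given by Lemma~\ref{drift}, we have $\beta\in J$, and Lemma~\ref{Phi}(iv) gives
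\[
J=e^\tau(J-\beta).
\]
Suppose that $J=\{0\}$. Then all these pairs have $\beta=0$, so the minimal sets $\cY_1a_\tau$ and $\cY_1$ meet and therefore coincide. As $\tau\ne0$ is arbitrarily small, $\cY_1$ is $A$-invariant. This contradicts Lemma~\ref{nontrivial}.

So $J$ has at least two points. Its stabilizer in the affine group of $\R$ is closed and not discrete, and hence contains a nontrivial one-parameter subgroup. Such a subgroup fixes at most one point, and each of its other orbits contains a half-line.
\end{proof}

\subsection{Propagation of constant curvature}\label{prop}

We shall use the following observation:
\begin{equation}\label{onto}
\text{a $C^1$ local isometry from an open half-space of $\HH^n$ to $M$ is onto.}
\end{equation}
Indeed, the half-space contains a closed ball of radius larger than the diameter of $M$, and minimizing geodesics from the image of its center lift to this ball.

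Call a basis $\nu_1,\dots,\nu_n$ of $T_xM$ \emph{good} if $\langle\nu_i\wedge\nu_j,\nu_i\wedge\nu_k\rangle\ne0$ for all distinct $i,j,k$. This is an open condition.

\begin{Lemma}\label{good}
If $Z\cap T_xM$ contains a good basis, then all sectional curvatures at $x$ are equal.
\end{Lemma}

\begin{proof}
By \eqref{codazzi}, the curvature operator preserves $\Lambda^2\nu_i^\perp$. Being symmetric, it also preserves the orthogonal complement $\nu_i\wedge T_xM$. Intersecting two such spaces shows that each $\nu_i\wedge\nu_j$ is an eigenvector. Eigenvectors that are not orthogonal have the same eigenvalue, so all these eigenvalues agree. The bivectors $\nu_i\wedge\nu_j$ span $\Lambda^2T_xM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
By Proposition~\ref{ray} and Lemma~\ref{Phi}(v), there are $y\in\cY_0$ and an open half-space $\mathcal H\subseteq\fg^+$ with $\Phi_y(\mathcal H)\subseteq\cY_*$. We first show that $\Omega=M$.

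\smallskip\noindent\emph{Case 1: $Z_0$ is not a compact leaf.}
The map $\Psi(w,t)=\Phi_y(w)a_t$ sends $\mathcal H\times\R$ into $\cY_0$. By Lemma~\ref{Phi}(i), (ii) and (iv), its partial derivative in a direction $w'\in\fg^+$ is $e^t\hat w'$. Its $t$-derivative generates the frame flow. These derivatives are continuous, so $\Psi$ is $C^1$. Measure the elements of $\fg^+$ by their horizontal parts, which fill $e_1^\perp$. Then the footpoint of $\Psi$ is a local isometry for the metric $e^{2t}|dw|^2+dt^2$, which makes $\mathcal H\times\R$ a hyperbolic half-space. By \eqref{onto}, $M=\pi(Z_0)\subseteq\Omega$.

\smallskip\noindent\emph{Case 2: $Z_0$ is a compact leaf $L$.}
Replacing $L$ by $-L$ if necessary, we have
\begin{equation}\label{tangent}
\Phi_y(\beta)\in\cY\qquad\text{for all }y\in\cY_0\text{ and }\beta\ge0.
\end{equation}
Put $c_\nu(r)=\exp(r\nu)$ for $\nu\in L$. Let $\rho$ be the supremum of the $r\geq0$ such that $c_\nu([0,r])\subseteq\Omega$ for all $\nu\in L$. We will show that $\rho=\infty$.

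First we show that $\rho>0$. Let $y\in\cY_0$ have $e_1=v$ and $e_n=\nu$, and identify the tangent spaces along $c_\nu$ by parallel transport. The field corresponding to $1\in\fr^+$ moves the footpoint in the direction $e_n$ and turns $e_n$ towards $-e_1$. By Lemma~\ref{Phi}(i), the last vector of $\Phi_y(\beta)$ is thus within $O(\beta^2)$ of the vector $\nu-\beta v$ at $c_\nu(\beta)$. By \eqref{tangent} it lies in $Z$. Its plaque crosses $c_\nu$ at a parameter $\beta+O(\beta^2)$ which depends continuously on $\beta$. So for every small $r>0$ and every unit $v\perp\nu$, the set $Z$ contains a vector $\nu-rv+O(r^2)$ at $c_\nu(r)$, with uniform error terms.

Let $v$ run through the vertices $v_1,\dots,v_n$ of a regular simplex in the unit sphere of $\nu^\perp$. The resulting vectors satisfy
\begin{align*}
\nu_1\wedge\dots\wedge\nu_n&=r^{n-1}\,\nu\wedge(v_1-v_2)\wedge\dots\wedge(v_1-v_n)+O(r^n),\\
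\langle\nu_i\wedge\nu_j,\nu_i\wedge\nu_k\rangle&=r^2\langle v_i-v_j,v_i-v_k\rangle+O(r^3).
\end{align*}
For small $r$ they form a good basis. By Lemma~\ref{good} and Schur's lemma, the curvature is constant on the immersed open collar $0<r<r_0$, for some $r_0>0$. By continuity it equals $-1$. Hence $\rho>0$.

Identify $\tilde L$ with a co-oriented hyperplane of $\HH^n$. Let $\mathcal C\subseteq\HH^n$ consist of the points on its positive side at distance $r\in[0,\rho]$ from it. Matching normal exponential maps defines a map $\Theta\colon\mathcal C\to M$. It is a local isometry, because the Jacobi equations along corresponding normal geodesics agree. So $\Theta$ lifts to frames and intertwines the fields $\hat\xi$. If $\rho=\infty$, then \eqref{onto} gives $\Omega=M$. Suppose that $\rho<\infty$.

In the upper half-space model, take $\tilde L=\{x_1=0\}$, and let $\tilde y$ be a frame along $\tilde L$ with $e_1$ pointing down and $e_n$ pointing towards $x_1>0$. Then $\tilde y\exp\beta$ is a horizontal translate of $\tilde y$, at distance $\operatorname{arcsinh}\beta$ from $\tilde L$. For $0\le\beta\le\sinh\rho$, all the paths in the definition of $\Phi$ stay in $\mathcal C$. Hence $\Phi_y(\beta)=\Theta(\tilde y\exp\beta)$, where $y=\Theta(\tilde y)$. By \eqref{tangent}, $\Theta$ therefore maps the normals of the hyperplanes $\{x_1=\text{const}\}$, over $\mathcal C$, into $Z$. Any point $\omega\in\partial\tilde L$ can serve as $\infty$ in this model. Let $\mathcal P_\omega$ denote the corresponding foliation by hyperplanes.

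Fix a point $q$ of the outer boundary $\partial_\rho\mathcal C=\{r=\rho\}$. As $\omega$ varies, the normals to $\mathcal P_\omega$ at $q$ fill the sphere
\[
\{\cos\vartheta\,\partial_r+\sin\vartheta\,v\mid v\perp\partial_r,\ |v|=1\},\qquad\cos\vartheta=1/\cosh\rho\in(0,1).
\]
A generic $n$-tuple on this sphere is a good basis. Indeed, each condition asks for the nonvanishing of an analytic function on the connected manifold $(S^{n-2})^n$, and none of these functions is identically zero. For the determinant, take a simplex. For the inner products, take $\nu_j=\nu_k\ne\nu_i$. Fix $\omega_1,\dots,\omega_n$ giving a good basis at $q$.

For each $k$, the foliation $\mathcal P_{\omega_k}$ is transverse to $\partial_\rho\mathcal C$. Choose a smooth unit vector field $\xi_k$ along $\partial_\rho\mathcal C$ near $q$ which is tangent to $\mathcal P_{\omega_k}$ and transverse to $\partial_\rho\mathcal C$. The map
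\[
\partial_\rho\mathcal C\times\R\ni(p,t)\mapsto\exp\bigl(t\,d\Theta(\xi_k(p))\bigr)\in M
\]
is a local diffeomorphism at $(q,0)$. Its $t$-curves lie in hypersurfaces of $Z$, since these are complete and totally geodesic, and the normals are parallel along them. So every point near $\Theta(q)$ carries an element of $Z$ close to the image of the $k$-th basis vector.

By Lemma~\ref{good} and Schur's lemma, a neighborhood of $\Theta(q)$ has constant curvature, necessarily $-1$. Thus the compact set $\{c_\nu(\rho)\mid\nu\in L\}$ lies in the interior of $\Omega$. This contradicts the definition of $\rho$.

\smallskip
In both cases $g$ is hyperbolic. Then $\operatorname{Isom}(\HH^n)$ acts on $PM$, and $\Phi_y(w)=y\exp w$. Choose $w_i\in\mathcal H$ whose distance to $\partial\mathcal H$ tends to infinity, and let $z$ be a limit point of $y\exp w_i$. Then $z\exp\fg^+\subseteq\cY$. By \eqref{veech}, $\cY$ contains a component of $PM$. Hence $Z=UM$.
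\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{B}]
If $Z'=\varnothing$, then $Z$ is a finite union of compact leaves. Otherwise $Z'$ contains a minimal set, and Theorems~\ref{C} and~\ref{D} show that $g$ is hyperbolic and $Z=UM$. By \eqref{odd}, $F(v)$ is then orthogonal to every $\nu\perp v$. As it is also orthogonal to $v$, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Parametrized by arclength, the trajectories of speed $s$ define the odd semi-spray flow $\varphi^t$ with $F=s^{-1}\mathrm Y$. By Lemma~\ref{closed}, $Z=Z^\varphi$ is a family. By hypothesis it is not a finite union of compact leaves.

By a theorem of G.~P.~Paternain and M.~Paternain \cite{PP1,PP2}, the weak stable and weak unstable bundles of an Anosov magnetic flow meet $\V$ trivially. This includes Anosov geodesic flows. The leaves of $Z$ are both totally $\varphi$-invariant and totally geodesic. So \eqref{H} holds for whichever of the two flows is assumed to be Anosov.

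Theorem~\ref{B} now shows that $g$ is hyperbolic and $Z^\varphi=UM$. As in the previous proof, $F=0$, that is, $\sigma=0$. Finally, a closed hyperbolic manifold of dimension at least $3$ with infinitely many closed totally geodesic hypersurfaces is arithmetic, by \cite[Theorem 1.1]{BFMS} applied to its orientation cover.
\end{proof}

\begin{rem}\label{limits}
The following examples delimit the statements.
\begin{enumerate}[(i)]
\item Some hyperbolicity is needed. In a product $N\times S^1$ with $\sigma$ pulled back from $N$, every slice $N\times\{t\}$ is totally $s$-magnetic.
\item Theorem~\ref{A} fails for $n=2$, as any surface of nonconstant negative curvature shows.
\item Oddness is needed in Theorem~\ref{B}. Let $g$ be conformal to a hyperbolic metric $g_0$, and parametrize the geodesics of $g_0$ by $g$-arclength. This gives an Anosov semi-spray flow satisfying the transversality condition, for which all totally geodesic hypersurfaces of $g_0$ are invariant.
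\item The conclusion $\sigma=0$ fails in codimension two. Take a closed complex hyperbolic manifold with infinitely many closed totally geodesic complex hypersurfaces, and let $\sigma$ be its K\"ahler form. These submanifolds are totally $s$-magnetic for every $s$.
\end{enumerate}
Two questions are not answered here. The first is whether transversality can be dropped for general odd semi-spray Anosov flows. The second is whether infinitely many maximal closed totally geodesic submanifolds, of dimension at least two and arbitrary codimension, force a closed negatively curved manifold to be locally symmetric. Our argument relies on codimension one already in Section~\ref{dyn}, where the normal bundle $\cN$ has a single stable and a single unstable direction.
\end{rem}

\end{document}
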